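\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cf}{\mathbf{1}}
\newcommand{\dG}{d_{\rm GHP}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Leb}{{\rm Leb}}

\begin{document}

\title[A continuous evolution of the Brownian sphere]{Up-down chains on random planar maps:\\ a continuous evolution of the Brownian sphere}
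\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a scaling limit in path space for a reversible Markov chain on planar quadrangulations that adds and removes one face at a time by local moves. Started from a critical Boltzmann quadrangulation with at least $n$ faces, the rescaled chain converges in the Gromov--Hausdorff--Prokhorov sense to a continuous, self-similar evolution of the Brownian sphere. One unit of limiting time takes order $n^{1+1/(2a)}=n^{2.2649\ldots}$ moves, where $\Gamma(1-2a)=2\Gamma(1-a)^2$. The main step is a stability theorem that does not refer to the dynamics: exchanging all the small subtrees of the coding tree changes the metric by a polynomially small amount, outside an event of superpolynomially small measure.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper constructs a continuous evolution of the Brownian sphere as the scaling limit of an up-down Markov chain on planar maps.

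Scaling limits of up-down chains have been obtained for increasingly rich structures. Borodin and Olshanski \cite{BO} and Petrov \cite{Pe} treated integer partitions. Forman, Rizzolo, Shi and Winkel \cite{FRSW} constructed the two-parameter interval partition diffusions, which are the limits for compositions; see also \cite{RW,SW}. Such diffusions are the building blocks of the Aldous diffusion on continuum trees \cite{FPRW}. A version of that process without distances is constructed in \cite{LMW}, and permutations and dense graphs are treated in \cite{FR}. Curien and Marzouk \cite{CM} recently obtained a diffusion of growing Brownian trees.

The next object in this sequence is the Brownian sphere, or Brownian map, which is built from a continuum tree and is the limit of uniform quadrangulations \cite{LG13,Mi}. For local dynamics on planar maps, there are polynomial bounds on mixing times \cite{Bud,CS}, and there are continuum dynamics for Liouville fields \cite{DS}. We know of no scaling limit in path space for a reversible local chain on such maps.

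\subsection{A chain on labelled trees and quadrangulations}

A \emph{labelled tree} $T$ is a finite rooted plane tree with integer labels $\ell(v)$ that vanish at the root and differ by $-1$, $0$ or $1$ along each edge. We write $|T|$ for its number of edges and $\bullet$ for the tree with no edges. The contour walk around $T$ has times $0,\ldots,2|T|$. Each of these is a place where a new leaf can be attached, and we call it a \emph{slot}. The Cori--Vauquelin--Schaeffer bijection, recalled in Section \ref{sec:maps}, turns $T$ into a quadrangulation $Q(T)$ of the sphere with $|T|$ faces and a marked vertex.

\begin{definition}\label{def:chain}
In the \emph{leaf chain}, each slot receives a new leaf at rate $1$, with a uniform label increment in $\{-1,0,1\}$. Each leaf other than the root is deleted at rate $4$.
\end{definition}

This is a Poissonized form of the leaf replanting chain that Caraceni and Stauffer \cite{CS} use to study edge flips. A move changes the number of faces of $Q(T)$ by one. It only alters edges within bounded graph distance of one vertex (Lemma \ref{lem:one}), although the set of available moves depends on distances to the marked vertex.

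The chain is irreducible and non-explosive. It is reversible for the probability measure
\[
\pi(T)=\tfrac12\,12^{-|T|},
\]
under which $Q(T)$ is a critical pointed Boltzmann quadrangulation. Under $\bP$, let $(T(t),\,t\in\BR)$ be the stationary leaf chain.

\subsection{The scaling limit}

Let $(\BM,\dG)$ be the Polish space of compact metric spaces carrying a finite measure, up to isomorphism, with the Gromov--Hausdorff--Prokhorov metric \cite{ADH}. We write $\vol$ for total mass and $o$ for the one-point space of zero mass. For real $n\ge1$, let $[T]_n\in\BM$ be the vertex set of $Q(T)$, with graph distances multiplied by $(9/8n)^{1/4}$ and mass $1/n$ at each vertex. The \emph{Brownian sphere of volume $v$} is the limit in law of $[T]_n$ when $T$ is uniform with $m$ edges and $m/n\to v$.

The function $\Gamma(1-a)^2/\Gamma(1-2a)$ decreases from $1$ to $0$ on $(0,\frac12)$. Hence there is a unique $a\in(0,\frac12)$ with
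\begin{equation}\label{eq:a}
\Gamma(1-2a)=2\,\Gamma(1-a)^2,\qquad\text{namely }a=0.39526\ldots
\end{equation}
Set $s_n=n^{1/(2a)}$ and $Y_n(t)=[T(s_nt)]_n$.

\begin{theorem}\label{thm:main}
Conditionally on $|T(0)|\ge n$, the process $Y_n$ converges in distribution in the Skorokhod space $\mathbb{D}(\BR,\BM)$, as $n\to\infty$, to a process $Y$ with continuous paths. The space $Y(0)$ is a Brownian sphere whose volume exceeds $v\ge1$ with probability $v^{-1/2}$.
\end{theorem}

The symmetries of the limit are best expressed without the conditioning. Write $\bN_n=\sqrt n\,\bP$.

\begin{proposition}\label{prop:main}
There is a $\sigma$-finite measure $\bN$ on continuous paths $\BR\to\BM$ that are not identically $o$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Convergence:} for $s\in\BR$ and $\varepsilon>0$, the law of $Y_n$ under $\bN_n$, restricted to $\{\vol\,Y_n(s)\ge\varepsilon\}$, converges weakly to the corresponding restriction of $\bN$.
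\item \emph{Stationarity and reversibility:} $\bN$ is invariant under time shifts and time reversal. On $\{Y(t)\neq o\}$, the space $Y(t)$ is a Brownian sphere with volume distributed as $v^{-3/2}dv/(2\Gamma(\frac12))$.
\item \emph{Self-similarity:} multiplying volumes by $\lambda$, distances by $\lambda^{1/4}$ and times by $\lambda^{1/(2a)}$ maps $\bN$ to $\sqrt\lambda\,\bN$.
\item \emph{Decay:} $\bN(Y(0)\neq o,\ Y(t)\neq o)\le C|t|^{-a}$.
\end{enumerate}
\end{proposition}

Continuity and (iv) show that $s_n$ is the right time scale. A map with order $n$ faces makes order $ns_n$ moves in this time, compared with $n^2$ for the chains of \cite{Pe,FRSW,FPRW}.

\subsection{Stability of distances}

The Brownian sphere is a measurable function of its coding tree, but this function comes with no modulus of continuity. Control of the trees therefore does not give tightness of the maps. Our main tool supplies a substitute.

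\begin{definition}
Let $T\sim\pi$ and $T'$ be obtained from a random labelled tree $S$ by grafting labelled forests $A_w$ and $A'_w$, respectively, into the slots $w$ of $S$. We call $(T,T')$ a \emph{switching pair} if, given $S$, the pairs $(A_w,A'_w)$ are independent and each is distributed as $(A'_w,A_w)$.
\end{definition}

Here a forest may be empty, and $|A_w|$ counts the edges that it adds to $S$.

\begin{theorem}\label{thm:stab}
For all $K,p\ge1$ there are $C,\delta_0>0$ such that, for every switching pair, all $n\ge1$ and all $\delta\in(0,\delta_0)$,
\[
\bN_n\Big(|T|\le Kn,\ \max_w\big(|A_w|\vee|A'_w|\big)\le\delta n,\ \dG\big([T]_n,[T']_n\big)>\delta^{1/250}\Big)\le C\delta^p.
\]
\end{theorem}

In our application $S$ has order $\sqrt n$ edges, so the two maps share a vanishing proportion of their vertices. We have not optimized the exponent $1/250$.

\subsection{Methods and related work}

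The proof of Theorem \ref{thm:stab} follows Kesten's martingale method in first-passage percolation \cite{Ke}. Changing one forest can only lengthen a geodesic that passes near it, and few forests are near a geodesic because balls have small volume. The volume bound that we prove is a discrete counterpart of one of Le Gall \cite{LG10}. It uses a supersolution of the recursion of Bouttier, Di Francesco and Guitter \cite{BDG}.

To analyse the dynamics we use the structure behind \cite{FRSW,RW}. The children of a vertex behave like the tables of an ordered up-down Chinese restaurant, and so form a splitting tree \cite{La}. Here each table is itself a copy of the whole process. This gives a nonlinear equation for the lifetime of a vertex. Fayolle, Krikun and Lasgouttes \cite{FKL} derived the analogous equation for unordered trees and used it to locate the ergodicity threshold.

Our equation has the form studied in the mode-coupling theory of glasses \cite{Go}, where \eqref{eq:a} is a familiar exponent relation. Perrupato and Rizzo \cite{PR} predict the same value of $a$ for kinetically constrained spins on trees, by a non-rigorous argument involving the bilinear form \eqref{eq:B} below. Relaxation slower than $n^2$ has been observed in simulations of leaf moves on branched polymers \cite{HRE}. We identify the limit by the method of moments, in the spirit of \cite{FS}.

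\begin{remark}
The number of faces fluctuates, as the total mass does in the self-similar evolutions of \cite{FRSW}. We do not treat chains with a fixed number of faces, such as edge flips. We also make no claim that $Y$, which forgets the root and the marked point, is a Markov process.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains estimates for a single quadrangulation, and Section \ref{sec:stab} proves Theorem \ref{thm:stab}. Section \ref{sec:life} studies lifetimes and derives \eqref{eq:a}. Section \ref{sec:tight} proves tightness. In Section \ref{sec:fdd} we identify the limit and prove Theorem \ref{thm:main} and Proposition \ref{prop:main}.

Constants $C,c>0$ may change from line to line. They may depend on fixed parameters such as $K,p,q$, but not on $n$, $m$, $\delta$ or $t$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Trees and maps}\label{sec:maps}

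Let $|T|=m\ge1$. Denote by $v_i$ the vertex visited at contour time $i$, by $H_i$ its height and by $\ell_i$ its label. The \emph{corners} of $T$ are the contour times modulo $2m$. To obtain $Q(T)$, add a vertex $v_*$ and join each corner $i$ to its \emph{successor}. This is the next corner in cyclic order with label $\ell_i-1$, or $v_*$ if there is none. The edges of $T$ are discarded. By convention, $Q(\bullet)$ is a single edge.

Under $\pi$, the tree is Galton--Watson with offspring law $(2^{-k-1},\,k\ge0)$, and $H$ is a simple random walk stopped just before it hits $-1$. In particular,
\begin{equation}\label{eq:size}
\pi(|T|=m)\sim \frac{m^{-3/2}}{2\Gamma(\frac12)}\qquad\text{and}\qquad\pi(\max H\ge h)=\frac1{h+1}.
\end{equation}
Define the rescaled \emph{code} $X_n(T)=(v,e,Z)$ by $v=m/n$, $e(s)=n^{-1/2}H_{2ns}$ and $Z(s)=n^{-1/4}\ell_{2ns}$. These functions are interpolated linearly on $[0,v]$, extended by zero, and compared in the uniform norm.

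We use three known facts about a uniform labelled tree $T$ with $m$ edges. For the first two, see \cite{LGM}. The third is the main result of \cite{LG13,Mi}.
\begin{enumerate}[label=(F\arabic*)]
\item $Q(T)$ is distributed as a uniform rooted quadrangulation with $m$ faces, with the root forgotten, and $v_*$ is a uniform vertex. The graph distance $d$ satisfies $d(v,v_*)=\ell(v)-\min\ell+1$ and, for either cyclic arc $[i,j]$,
\begin{equation}\label{eq:dcirc}
d(v_i,v_j)\le\ell_i+\ell_j-2\min_{[i,j]}\ell+2 .
\end{equation}
\item For $q\ge1$, we have $\bE|\ell_i-\ell_j|^{4q}\le C|i-j|^q$ and $\bE[(\max H)^{2q}]\le Cm^q$.
\item There is a measurable map $\Psi$ such that, if $m/n\to v>0$, then $(X_n(T),[T]_n)$ converges in law to a pair $(X,\Psi(X))$.
\end{enumerate}
We set $\Psi(0,0,0)=o$. Summing (F2) against \eqref{eq:size} gives, for $x>0$,
\begin{gather}
\bN_n\big(|T|\le Kn,\ \max H>x\sqrt n\big)\le Cx^{-2q},\label{eq:height}\\
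\lim_{\varepsilon\downarrow0}\ \sup_n\ \bN_n\big(|T|\le\varepsilon n,\ \|e\|_\infty+\|Z\|_\infty>x\big)=0.\label{eq:small}
\end{gather}

\subsection{Volumes of balls}

\begin{lemma}\label{lem:vol}
Let $T$ be uniform with $m$ edges. For integers $R\ge1$ and real $V>0$,
\[
\bP\big(\text{some ball of radius $R$ in $Q(T)$ has at least $V$ vertices}\big)\le C(m/V)^2e^{-cV/R^4}.
\]
\end{lemma}

\begin{proof}
Call a vertex \emph{low} if its label is at most $\min\ell+R$. We show that
\begin{equation}\label{eq:low}
\bP(\text{there are at least $V$ low vertices})\le C(m/V)e^{-cV/R^4}.
\end{equation}
This suffices by (F1). Indeed, a ball with $V$ vertices contains $v_*$ with probability $V/(m+2)$, and it then lies within distance $2R$ of $v_*$.

First consider an unconditioned labelled Galton--Watson tree, shifted to have root label $y$. Let
\[
\varphi(y)=\bE\big[\exp\big(\lambda\#\{v\colon\ell(v)\le2R+2\}\big);\ \min\ell\ge2\big].
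\]
Write $\bar\varphi(y)$ for the average of $\varphi$ over $y-1,y,y+1$. Then $\varphi(1)=0$, and for $y\ge2$, the function $\varphi$ is the minimal non-negative solution of
\[
\varphi(y)=e^{\lambda\cf\{y\le2R+2\}}\sum_{k\ge0}2^{-k-1}\bar\varphi(y)^k.
\]
For $u(y)=1/(4y^2)$ and $y\ge2$, we have $\bar u-u\ge1/(2y^4)$ and $u\bar u\le1/(4y^4)$. Hence $(1-u)(1+\bar u)\ge1+1/(4y^4)$. Thus $1-u$ is a supersolution when $\lambda=cR^{-4}$, and for this $\lambda$ we get $\varphi\le1$.

Call a contour time $i$ \emph{bad} if all labels up to time $i$ are at least $\ell_i-R$, and at least $V/4$ vertices visited by then have label at most $\ell_i+R$. Suppose that there are $V$ low vertices. One half of the contour visits $V/2$ of them, and by reflection we may assume, at the cost of a factor $2$, that it is the first half. Then at least $V/4$ times $i\le m$ are bad.

By the ballot theorem, a given non-negative path of length $i\le m$ ending at height $h$ is the initial part of $H$ with probability at most $C(h+1)2^{-i}$. Cut this path at its last visits to $0,\ldots,h-1$. This gives $h+1$ trees, rooted along the ancestral line of $v_i$, and $2^{-i}$ is twice the product of their Galton--Watson probabilities.

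Now take $h+1$ independent Galton--Watson trees. They have at most $m$ edges in total with probability at most $e^{-ch/\sqrt m}$. Given the labels of their roots, they satisfy the conditions for a bad time with probability at most $e^{-\lambda V/4}$, because $\varphi\le1$. By the Cauchy--Schwarz inequality,
\[
\bE\,\#\{i\le m\colon i\text{ is bad}\}\le C\sum_{h\ge0}(h+1)e^{-ch/(2\sqrt m)}e^{-\lambda V/8}\le Cme^{-\lambda V/8}.
\]
Markov's inequality gives \eqref{eq:low}.
\end{proof}

For $T\neq\bullet$, define
\begin{equation}\label{eq:XiUps}
\Xi(T)=\max_{i\neq j}\frac{1+|\ell_i-\ell_j|}{n^{1/4}(|i-j|/n)^{4/17}},\qquad
\Upsilon(T)=\max_{z,\ R\ge1}\frac{\#\{i\colon d(z,v_i)\le R\}}{n\,(R/n^{1/4})^{15/4}},
\end{equation}
where $i,j$ are contour times and $z$ is a vertex of $Q(T)$. Set both to zero for $T=\bullet$. By \eqref{eq:dcirc},
\begin{equation}\label{eq:diam}
d(v_i,v_j)\le2\,\Xi\, n^{1/4}(|i-j|/n)^{4/17}.
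\end{equation}

\begin{lemma}\label{lem:moments}
For $q\ge35$, we have $\bN_n\big[\Xi^q+\Upsilon^q;\ |T|\le Kn\big]\le C$.
\end{lemma}

\begin{proof}
Condition on $|T|=m$, and let $\Xi_m,\Upsilon_m$ be defined with $m$ in place of $n$. Then $\Xi=(m/n)^{1/68}\Xi_m$ and $\Upsilon=(m/n)^{1/16}\Upsilon_m$. By \eqref{eq:size}, it suffices to bound the moments of $\Xi_m$ and $\Upsilon_m$ uniformly in $m$.

For $\Xi_m$, this follows from (F2) and Kolmogorov's criterion. For $\Upsilon_m$, note that each non-root vertex is the upper end of two contour steps, and that $d(v_i,v_{i+1})\le3$. So the numerator in \eqref{eq:XiUps} is at most three times the number of vertices within distance $R+3$ of $z$. Let $\rho=R/m^{1/4}$. For $\rho\ge1$ the ratio is at most $3$. For $\rho<1$, by Lemma \ref{lem:vol}, it exceeds $y\ge1$ with probability at most $C\rho^{-15/2}\exp(-cy\rho^{-1/4})$. Summing over dyadic $R$ gives an exponential tail.
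\end{proof}

\section{Stability of distances}\label{sec:stab}

\subsection{Changing one forest}

We use the same letter for a slot and for its vertex.

\begin{lemma}\label{lem:one}
Let $T$ and $T'$ be obtained from $T_0$ by grafting two forests into the same slot $w$. Suppose that all labels in both forests are within $\Delta-1$ of $\ell(w)$, where $\Delta\ge1$. Let $x,y$ be vertices of $T_0$, and let $\gamma$ be a geodesic from $x$ to $y$ in $Q(T)$. Then, with $d'$ the distance in $Q(T')$,
\[
d'(x,y)\le d(x,y)+10\Delta\,\cf\{d(w,\gamma)\le5\Delta\}.
\]
Moreover, every edge of $Q(T)$ that is missing from $Q(T')$ lies within distance $5\Delta$ of $w$.
\end{lemma}

\begin{proof}
One corner of $T_0$ is replaced by a cyclic interval $I$ of corners of $T$, which starts and ends at $w$, and by an interval $I'$ in $T'$. The other corners, which we call \emph{outer}, are common to both trees. We identify the two marked vertices.

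Call an outer corner \emph{linked} if its label is at most $\ell(w)+\Delta$ and, on one of the two arcs joining it to $I$, all labels are at least $\ell(w)-\Delta$. This notion is the same for $T$ and $T'$. By \eqref{eq:dcirc}, linked corners are within distance $3\Delta+2\le5\Delta$ of $w$ in both maps. The same bound holds for the corners of $I$ in $Q(T)$.

Consider the edge of $Q(T)$ from a corner $c$ to its successor.
\begin{itemize}
\item If $c\in I$, then the successor is in $I$, is linked, or is $v_*$.
\item If $c$ is outer and its successor is found before $I$ is reached, then the edge is unchanged.
\item If $c$ is outer and $\ell(c)\le\ell(w)-\Delta+1$, then the edge is unchanged, because the label $\ell(c)-1$ occurs in neither $I$ nor $I'$.
\item Otherwise, all labels from $c$ to the first corner of $I$ are at least $\ell(c)-1$. Then $c$ is linked, and its successor is in $I$, is linked, or is $v_*$.
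\end{itemize}
If $v_*$ occurs in the first or last case, then all labels of $T$, and hence of $T'$, are at least $\ell(w)-\Delta+1$. So $v_*$ is then within distance $\Delta$ of $w$ in both maps.

Thus the ends of a missing edge are within distance $5\Delta$ of $w$ in $Q(T)$, and also in $Q(T')$ if they belong to $T_0\cup\{v_*\}$. If $\gamma$ uses missing edges, replace its part from the first to the last such edge by a path through $w$ in $Q(T')$, of length at most $10\Delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}

We may assume $\delta\ge1/n$, as otherwise all the forests are empty on the event in question. We call an event \emph{negligible} if its $\bN_n$-measure is $O(\delta^p)$ for every $p$.

Let $\cG$ be generated by $S$ and the unordered pairs $\{A_w,A'_w\}$. Given $\cG$, the tree $T=T_\epsilon$ takes one member of each pair according to independent fair signs $\epsilon=(\epsilon_w)$, and $T'=T_{-\epsilon}$. We write $\Xi,\Upsilon$ for the quantities \eqref{eq:XiUps} of $T$, and $\Xi'=\Xi(T')$. Set
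\[
m_w=1+2|A_w|+2|A'_w|,\qquad M=\sum_wm_w,\qquad\eta=\delta^{1/50}.
\]
We work on the event, which lies in $\cG$, that all forests have at most $\delta n$ edges. On it, $m_w\le5\delta n$.

\smallskip\noindent\emph{Step 1: reductions.}
Given $\cG$, the variable $2|T|+1=\sum_w(1+2|A_w|)$ has mean at least $M/2$. On $\{M>8Kn\}$, Hoeffding's inequality therefore gives $\bP(|T|\le Kn\mid\cG)\le e^{-c/\delta}$. Also $\bN_n(M>8Kn)\le C$ by \eqref{eq:size}. So we may assume $M\le8Kn$.

If $M\le\eta n$, then by \eqref{eq:diam} both rescaled maps are within $C(1+\Xi+\Xi')\eta^{4/17}$ of $o$. Since $\eta^{4/17}=\delta^{2/425}$ and $2/425>1/250$, Lemma \ref{lem:moments} settles this case.

Call a slot \emph{active} if one of its two forests is non-empty. For such a slot, let $\Delta_w$ be $1$ plus the largest value of $|\ell-\ell(w)|$ on the two forests. Designate, in a $\cG$-measurable way, a non-empty forest that attains this value as the \emph{major} one. We have $\Delta_w\le(\Xi\vee\Xi')n^{1/4}(2\delta)^{4/17}$. By Lemma \ref{lem:moments}, we may now restrict to
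\[
\cH=\big\{\eta n<M\le8Kn,\ \max m_w\le5\delta n,\ \max\Delta_w\le\delta^{2/9}n^{1/4}\big\}\in\cG .
\]
By \eqref{eq:size}, $\bN_n(\cH)\le C/\delta$. Write $\|\cdot\|_q$ for the $L^q$ norm under $\bN_n$ restricted to $\cH$. For $q\ge35$,
\begin{equation}\label{eq:norms}
\|1+\Xi\|_q+\|1+\Xi'\|_q+\|1+\Upsilon\|_q\le C\delta^{-1/q}.
\end{equation}

\smallskip\noindent\emph{Step 2: counting slots near a geodesic.}
Let $R\le\delta^{2/9}n^{1/4}$ be one of $1,2,4,\ldots$, and set
\[
\rho=R/n^{1/4},\qquad L=n(\rho/\Xi)^{17/4}.
\]
An \emph{$R$-slot} is an active slot with $R\le\Delta_w<2R$. If $T$ contains the major forest of an $R$-slot, then this forest occupies at least $L$ contour steps, by \eqref{eq:XiUps}. Each major forest lies in $T$ or in $T'$. So the number $N_R$ of $R$-slots satisfies
\[
N_R\le C\rho^{-17/4}(\Xi+\Xi')^{17/4}.
\]
List the $R$-slots in contour order. Let $\Theta_R$ be the length of the longest run in this list at which $T$ does not take the major forest. Then $\bP(\Theta_R\ge j\mid\cG)\le N_R2^{-j}$ for $j\ge1$. Hence $\bE[\Theta_R^q\mid\cG]\le CN_R$, and
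\begin{equation}\label{eq:Theta}
\|1+\Theta_R\|_q\le C(\delta\rho^5)^{-1/q}.
\end{equation}

Cut the contour times of $T$ into consecutive blocks of $\lceil L\rceil$ times, the last one possibly shorter. By \eqref{eq:diam}, each block has diameter at most $2R$ in $Q(T)$. At most $\Theta_R+1$ of the $R$-slots start in any one block. Otherwise a whole major forest would fit into the block, which spans fewer than $L$ steps.

The blocks that meet a ball of radius $11R$ lie in the concentric ball of radius $13R$. So there are at most
\[
1+C\Upsilon n\rho^{15/4}/L=1+C\Upsilon\,\Xi^{17/4}\rho^{-1/2}
\]
of them. By \eqref{eq:diam}, a geodesic between vertices of $S$ has length at most $C\Xi n^{1/4}$. Its $10R$-neighbourhood is thus covered by $C(1+\Xi)/\rho$ balls of radius $11R$. Altogether, the number of $R$-slots within distance $10R$ of such a geodesic is at most
\begin{equation}\label{eq:count}
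C\rho^{-3/2}(1+\Theta_R)(1+\Upsilon)(1+\Xi)^{21/4}.
\end{equation}

\smallskip\noindent\emph{Step 3: concentration of one distance.}
Let $x,y$ be $\cG$-measurable vertices of $S$. We may assume $x\ne y$. Let $f(\epsilon)$ be their distance in $Q(T_\epsilon)$, divided by $n^{1/4}$. Write $\epsilon^w$ for $\epsilon$ with the sign at $w$ reversed, and set
\[
V_w=\big(f(\epsilon^w)-f(\epsilon)\big)_+^2,\qquad V=\sum_wV_w.
\]
Fix a geodesic from $x$ to $y$ in $Q(T)$. By Lemma \ref{lem:one}, an $R$-slot has $V_w\le(20\rho)^2$, and $V_w=0$ unless $w$ is within distance $10R$ of this geodesic. So \eqref{eq:count} gives
\[
V\le C\sum_R\rho^{1/2}(1+\Theta_R)(1+\Upsilon)(1+\Xi)^{21/4}.
\]
The sum is over dyadic scales with $\rho\le\delta^{2/9}$. By H\"older's inequality, \eqref{eq:norms} and \eqref{eq:Theta}, we get $\|V\|_q\le C\delta^{1/10}$ for all large $q$.

Reveal the signs one at a time. Let $\cF_w$ be generated by $\cG$ and the signs revealed before $w$, and let $D_w$ be the martingale increment of $f$ at $w$. Jensen's inequality and the symmetry $\epsilon\leftrightarrow\epsilon^w$ give
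\[
D_w^2\le\tfrac14\bE\big[(f(\epsilon^w)-f(\epsilon))^2\mid\cF_w\big]=\tfrac12\bE[V_w\mid\cF_w].
\]
Conditionally on $\cG$, we apply two inequalities from \cite{Bur}. The first bounds the $L^{2q}$ norm of a martingale by a constant times that of its square function. The second bounds the $L^q$ norm of $\sum_w\bE[V_w\mid\cF_w]$ by a constant times that of $V$. Integrating over $\cH$, we obtain
\[
\|f(\epsilon)-f(-\epsilon)\|_{2q}\le2\,\big\|f-\bE[f\mid\cG]\big\|_{2q}\le C\|V\|_q^{1/2}\le C\delta^{1/20}.
\]
Hence $\cH\cap\{|f(\epsilon)-f(-\epsilon)|>\delta^{1/25}\}$ is negligible, uniformly in $x,y$.

\smallskip\noindent\emph{Step 4: comparing the spaces.}
Split the slots of $S$ into at most $C/\eta$ consecutive groups, each of total weight $\sum m_w\le2\eta n$. This can be done in a $\cG$-measurable way. Let $x_j$ be the first vertex of group $j$. By Step 3, outside a negligible event, all the distances between the $x_j$ agree in the two maps up to $\delta^{1/25}n^{1/4}$.

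In each tree, group $j$ corresponds to an interval of contour times. By \eqref{eq:diam}, this interval stays within rescaled distance $C(\Xi+\Xi')\eta^{4/17}$ of $x_j$.

Give each contour step mass $1/(2n)$, placed at its upper vertex. Up to mass $2/n$, this produces the measures of $[T]_n$ and $[T']_n$. The two masses of group $j$ differ by $n^{-1}\big|\sum_w(|A_w|-|A'_w|)\big|$, where $w$ runs over the group. By Khintchine's inequality, this has $\|\cdot\|_q$-norm at most $C(\delta\eta)^{1/2}\delta^{-1/q}$. So, outside a negligible event, these differences sum to at most $\delta^{1/3}$.

Matching the groups of $T$ with those of $T'$ now gives
\[
\dG([T]_n,[T']_n)\le C\big((1+\Xi+\Xi')\,\delta^{2/425}+\delta^{1/25}+\delta^{1/3}\big).
\]
By \eqref{eq:norms}, this exceeds $\delta^{1/250}$ only on a negligible event.\qed

\section{Lifetimes of vertices}\label{sec:life}

We record the slot or leaf used in each move, so that vertices keep their identities. Detailed balance holds move by move, so the stationary chain with this record is still reversible. Each non-root vertex has a \emph{life}, the time interval from its birth to its death, which lies inside the life of its parent. Its \emph{history} consists of its birth time and the subsequent evolution of its subtree. The label increments are i.i.d.\ and independent of the unlabelled dynamics, and we ignore them in this section.

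\subsection{Renewal structure}

The subtree of a newborn vertex evolves as the leaf chain started from $\bullet$ and killed at rate $4$ while at $\bullet$. Let $\mathcal{P}$ be its law, $\tau$ its lifetime, and $F(t)=\mathcal{P}(\tau>t)$.

Equip the stationary chain with an independent Poisson clock of rate $4$. A \emph{ring} is a point of this clock at which the state is $\bullet$. The rings form a stationary renewal process of intensity $4\pi(\bullet)=2$. They cut the path into \emph{pieces} of law $\mathcal{P}$. Hence $\int_0^\infty F=\frac12$, and the pieces, viewed as histories, have intensity
\[
\Lambda=2\,\Leb\otimes\mathcal{P}.
\]
Restricted to lives that contain a given time, $\Lambda$ is a probability measure, under which the subtree at that time has law $\pi$.

The probability of no ring in $[0,t]$ is $G(t)=2\int_t^\infty F$. This is a survival probability for a killed reversible chain started from $\pi$. By the spectral theorem, $G$ and $F=-G'/2$ are completely monotone.

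Let $k(T)$ be the number of slots at the root, which is one more than its number of children. Started from $\bullet$, the process $k(T(t))$ is the population size of a splitting tree. Individuals give birth at rate $1$, their lifetimes are independent copies of $\tau$, and the ancestor is immortal. The mean $W(t)$ of this population solves
\begin{equation}\label{eq:W}
W=1+W*F.
\end{equation}
The population size has a geometric law on $\{1,2,\ldots\}$ \cite[Section 5]{La}. So the chain is at $\bullet$ at time $t$ with probability $1/W(t)$. Decomposing at the last ring gives
\begin{equation}\label{eq:ring}
1=F+4\,(1/W)*F.
\end{equation}

Set $g=2-W$. For decreasing $C^1$ functions $f,h$, define
\begin{equation}\label{eq:B}
B_t(f,h)=\int_0^t\big(f(t-y)-f(t)\big)\,|h'(y)|\,dy=\iint_{x,y\le t<x+y}f'(x)h'(y)\,dx\,dy .
\end{equation}
The second expression shows that $B_t$ extends to a symmetric bilinear form.

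\begin{lemma}
The function $g$ is completely monotone and decreases from $1$ to $0$. With $\psi(x)=x^2/(2-x)$, it satisfies
\begin{equation}\label{eq:mct}
B_t(g,g)+B_t(\psi\circ g,\,g)-g'(t)=\psi(g(t)).
\end{equation}
Moreover, the Laplace transforms satisfy $\widehat g(s)\sim2\widehat G(s)$ as $s\downarrow0$.
\end{lemma}

\begin{proof}
By \eqref{eq:W}, $W$ increases from $1$ to $2$, and $W'$ has Laplace transform $\widehat F/(1-\widehat F)=s\widehat W\widehat F$. Now $\widehat F$ is a Stieltjes function bounded by $\frac12$ on $(0,\infty)$, and $z\mapsto z/(1-z)$ preserves the upper and lower half-planes. By the half-plane characterization of Stieltjes functions \cite[Chapter 7]{SSV}, $\widehat F/(1-\widehat F)$ is again such a function. Hence $W'=-g'$ is completely monotone.

By \eqref{eq:ring}, $s\widehat F\,(1+4\widehat{1/W})=1$. Multiplying by $\widehat W$ and inverting gives $W'+4(1/W)*W'=W$. Since $4/W=2+g+\psi\circ g$, the convolution term equals
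\[
B_t(g+\psi\circ g,\,g)+\frac{4(1-g(t))}{2-g(t)},
\]
and \eqref{eq:mct} follows. Finally, $2\widehat F=1-s\widehat G$ gives $\widehat g=2\widehat G/(1+s\widehat G)$.
\end{proof}

\subsection{The exponent}

\begin{proposition}\label{prop:exp}
There is $c_*\in(0,\infty)$ such that, as $t\to\infty$,
\[
g(t)\sim2G(t)\sim c_*t^{-a}\qquad\text{and}\qquad4F(t)\sim ac_*t^{-1-a}.
\]
\end{proposition}

\begin{proof}
We prove the claim for $g$. The others then follow from Karamata's Tauberian theorem and the monotone density theorem.

\smallskip\noindent\emph{Step 1: rough bounds.}
By \eqref{eq:B} and \eqref{eq:mct},
\[
(g(t/2)-g(t))^2\le B_t(g,g)\le g(t)^2/(2-g(t)).
\]
As $1+2^{-1/2}<2^{4/5}$, and as $g$ is convex, it follows that
\begin{equation}\label{eq:rough}
g(s)\le C(t/s)^{4/5}g(t)\quad\text{for }0<s\le t,\qquad|g'(t)|\le Cg(t)/t .
\end{equation}
For $t\ge1$ this gives
\[
1/t\le Cg(t)^{5/4},\qquad\int_0^tg\le Ctg(t),\qquad\int_0^tg^2\le\int_0^tg^{6/5}\le Ctg(t)^{6/5}.
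\]
In \eqref{eq:B}, one of $x,y$ exceeds $t/2$. Using $\psi(x)\le x^2$ and $\psi'(x)\le3x$ on $[0,1]$, we find
\[
B_t(\psi\circ g,g)\le|g'(t/2)|\Big(\int_0^tg^2+3g(t/2)\int_0^tg\Big)\le Cg(t)^{11/5}.
\]
So \eqref{eq:mct} becomes
\begin{equation}\label{eq:approx}
B_t(g,g)=\tfrac12g(t)^2\big(1+O(g(t)^{1/5})\big).
\end{equation}
The same splitting gives $B_t(g,g)\le Ctg(t)|g'(t/2)|$. Together with \eqref{eq:approx} and \eqref{eq:rough}, this shows that $|g'(t)|\ge cg(t)/t$ for large $t$. Hence $g(t)\le Ct^{-c}$.

\smallskip\noindent\emph{Step 2: an averaging identity.}
Let $w(t)=t^{-a}$ and $u=g/w$. A beta integral and \eqref{eq:a} give
\[
B_t(w,w)=\Big(1-\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}\Big)t^{-2a}=\tfrac12w(t)^2.
\]
Therefore $B_t(g,g)-\frac12g(t)^2=B_t\big(g-u(t)w,\ g+u(t)w\big)$. The first argument on the right vanishes at $t$. Dividing by $g(t)^2$ and using \eqref{eq:approx}, we obtain for $t\ge1$
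\begin{equation}\label{eq:avg}
\int_0^1\Big(\frac{u(tx)}{u(t)}-1\Big)\kappa_t(x)\,dx=O(t^{-c}),\quad\text{where}\quad
\kappa_t(x)=x^{-a}\Big(\frac{t\,|g'(t-tx)|}{g(t)}+\frac{a}{(1-x)^{1+a}}\Big).
\end{equation}
By \eqref{eq:rough}, $a\le\kappa_t(x)\le Cx^{-a}(1-x)^{-9/5}$.

\smallskip\noindent\emph{Step 3: maximum principle.}
Let $\overline u(t)=\max_{[0,t]}u$. If $u(t)=\overline u(t)$, then the integrand in \eqref{eq:avg} is non-positive. Keeping only $x\le\frac12$ gives $1-\overline u(t/2)/u(t)\le Ct^{-c}$. Apply this at a time where the maximum over $[0,t]$ is attained. We get $\overline u(t)\le(1+Ct^{-c})\overline u(t/2)$ for all large $t$, so $u$ is bounded.

Next fix $r\ge1$ and let $\underline u(t)=\min_{[r,t]}u$. Suppose $t\ge4r$ and $u(t)=\underline u(t)$. Then the integrand is non-negative on $[r/t,1]$, and $[0,r/t]$ contributes at least $-C(r/t)^{1-a}$. Keeping $x\in[r/t,\frac12]$ gives
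\[
\underline u(t/2)/u(t)\le1+Ct^{-c}+C(r/t)^{1-a}.
\]
Iterating over dyadic scales as before, we find for $r'\ge4r$ that
\begin{equation}\label{eq:min}
\inf_{[r,\infty)}u\ \ge\ \exp\big(-C(r')^{-c}-C(r/r')^{1-a}\big)\min_{[r,r']}u .
\end{equation}
In particular, $c_*=\limsup u$ lies in $(0,\infty)$.

Choose $t_j\to\infty$ with $u(t_j)\to c_*$. By \eqref{eq:rough}, $|u'(t)|\le C/t$. Hence $(u(t_jx)-u(t_j))_+$ is at most $C(1-x)$, and it tends to $0$ for each $x\in(0,1)$. By dominated convergence, the positive part of the integrand in \eqref{eq:avg} has vanishing integral. So the same holds for the negative part. Thus $u(t_jx)\to c_*$ in $L^1(dx)$, and then locally uniformly on $(0,1]$ by the bound on $u'$. Apply \eqref{eq:min} with $r=\delta t_j$ and $r'=t_j$. Letting $j\to\infty$ and then $\delta\downarrow0$ gives $\liminf u\ge c_*$.
\end{proof}

\subsection{From a vertex to its parent}

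The children of a vertex with history distributed as $\Lambda$ are the children of the root that lie in one piece of the stationary chain. The next lemma therefore describes the life of a parent, seen from its children.

\begin{lemma}\label{lem:palm}
Consider the children of the root in the stationary chain.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Their histories have intensity $\Lambda$. Under the Palm measure of a child with life $J$, the rest of the process depends on its history only through $J$. During $J$, the parts of the tree to its left and right are two independent stationary chains. The distances from $J$ to the previous ring and to the next ring each have tail function $g$.
\item Pairs of children with overlapping lives, the first to the left of the second, have intensity $\Lambda\otimes\Lambda$.
\item The intensity of $j$-tuples of distinct children is at most $C_j\Lambda^{\otimes j}$. Let $U$ be an interval of length $x$ that is determined by their lives and disjoint from them. Then the tuples for which $U$ contains no ring have intensity at most $\varepsilon_j(x)\Lambda^{\otimes j}$, where $\varepsilon_j(x)\to0$ as $x\to\infty$.
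\end{enumerate}
\end{lemma}

\begin{proof}
(i) Children are born at rate $k(T(t))$, which has mean $2$, and they receive independent histories. So the intensity is $\Lambda$. Under the Palm measure, the state just before the birth has law $\frac12k\,\pi$, and the slot is uniform. The parts $A$ and $A'$ on its two sides thus have probability $\frac14 12^{-|A|-|A'|}=\pi(A)\pi(A')$. They evolve independently during $J$. At the end of $J$ they merge into a tree of law $\frac12k\,\pi$, which continues as a single chain. By reversibility, the same description holds backwards from the start of $J$.

Again by reversibility, a chain started from $\frac12k\,\pi$ is at $\bullet$ at time $s$ with probability $\frac12\pi(\bullet)W(s)=W(s)/4$. Decomposing at the last ring, the probability of a ring within time $x$ is $W*F(x)=1-g(x)$.

(ii) During the life of the earlier child, births on a prescribed side occur at mean rate $2$, by (i).

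(iii) Let the birth times be $b_1<\cdots<b_j$. By the compensation formula, the intensity has density $\bE\prod_ik^+(b_i-)$ with respect to $(\Leb\otimes\mathcal{P})^{\otimes j}$. Here $k^+$ counts the root slots of the process in which the $j$ children have been inserted. The other children of this process form a splitting tree with immigration at rate at most $j+1$. They can thus be realized as a subset of the children in $j+1$ independent stationary chains. So $k^+$ has bounded moments of all orders, which gives the first claim.

There is a ring in $U$ as soon as the clock strikes in $U$ while all $j+1$ dominating chains are at $\bullet$. By positive recurrence, this fails with probability tending to $0$ as $x\to\infty$. The second claim follows by the Cauchy--Schwarz inequality.
\end{proof}

Part (i) defines a Markov kernel from the life of a vertex to the life of its parent. We call the resulting chain $J_0\subset J_1\subset\cdots$ the \emph{ancestral chain}. Each of its two endpoints moves as a random walk with step tail $g$. Iterating (i) shows that the vertices at any fixed height have intensity $\Lambda$, and that the lives of their successive non-root ancestors follow the ancestral chain.

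\section{Tightness}\label{sec:tight}

Fix $t>0$, and let $S$ be the labelled tree of vertices that are alive throughout $[0,t]$. Then $T(0)$ and $T(t)$ are obtained from $S$ by grafting forests $A_w(0)$ and $A_w(t)$.

\begin{lemma}\label{lem:switch}
$(T(0),T(t))$ is a switching pair.
\end{lemma}

\begin{proof}
Fix a labelled tree $\mathbf{s}$, and consider the law of the path on $[0,t]$ restricted to $\{S=\mathbf{s}\}$. The initial weight $\frac12 12^{-|\mathbf{s}|}\prod_w12^{-|A_w(0)|}$ factorizes over the slots. As long as no vertex of $\mathbf{s}$ dies, the forests evolve as independent leaf chains. So the restricted law is proportional to a product over slots.

Each factor is the law of a stationary chain on $[0,t]$, restricted to the event that no non-root vertex survives. For the slot of a non-root leaf of $\mathbf{s}$, it is also weighted by $\exp(-4\int_0^t\cf\{A_w(r)\text{ is empty}\}\,dr)$. Each factor is invariant under time reversal, which exchanges $A_w(0)$ and $A_w(t)$.
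\end{proof}

Let $\sigma=\sigma(t)=1/(\sqrt n\,g(t))$. Then $\sigma\ge n^{-1/2}$, and by Proposition \ref{prop:exp}, $\sigma$ is comparable to $((t\vee1)/s_n)^a$.

\begin{lemma}\label{lem:two}
For all $K,p\ge1$, if $\sigma$ is small enough, then
\[
\bN_n\Big(|T(0)|\le Kn,\ \dG\big([T(0)]_n,[T(t)]_n\big)>\sigma^{1/500}\Big)\le C\sigma^p .
\]
\end{lemma}

\begin{proof}
We apply Theorem \ref{thm:stab} with $\delta=\sigma^{1/2}$. We must show that, outside an event of measure $O(\sigma^p)$, no forest has more than $\delta n$ edges. By \eqref{eq:height}, we may assume that $T(0)$, and hence $S$, has height at most $\sqrt n/\sigma$. By time reversal, it then suffices to treat the forests $A_w(0)$ grafted below this height. Let $h=\lceil\sqrt{\sigma n}\,\rceil$.

Suppose that one of these forests has height at least $3h$. Then it contains $h$ vertices, at height at most $C\sqrt n/\sigma$, with two properties. Each has descendants $h$ generations higher at time $0$, and each has a non-root $h$-th ancestor that is dead at time $t$. The second property forces $h$ steps of the right endpoint of the ancestral chain to be at most $t$. By \eqref{eq:size}, the expected number of such vertices at a given height is at most $h^{-1}(1-g(t))^h$. So this event has measure at most
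\[
C\sqrt n\cdot\frac{\sqrt n}{\sigma}\cdot\frac{e^{-hg(t)}}{h^2}\le C\sigma^{-2}\exp(-\sigma^{-1/2}).
\]

Suppose next that one of these forests has height less than $3h$ and more than $\delta n$ edges. Then there are at least $\delta n$ contour times, at height at most $C\sqrt n/\sigma$, after which the contour moves by at most $3h$ during $\lfloor\delta n\rfloor$ steps. The stopped random walk visits each level twice on average. By the Markov property, this event has measure at most
\[
\frac{C\sqrt n}{\delta n}\cdot\frac{\sqrt n}{\sigma}\,e^{-c\delta n/h^2}\le C\sigma^{-3/2}\exp(-c\sigma^{-1/2}).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:modulus}
For all $L,x>0$,
\[
\lim_{\delta\downarrow0}\ \limsup_{n\to\infty}\ \bN_n\Big(\sup_{s,t\in[-L,L],\ |s-t|\le\delta}\dG(Y_n(s),Y_n(t))>x\Big)=0 .
\]
\end{proposition}

\begin{proof}
We first show that, for $K,p\ge1$ and small $\delta$,
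\begin{equation}\label{eq:max}
\limsup_{n\to\infty}\ \bN_n\Big(|T(0)|\le Kn,\ \sup_{t\in[0,\delta]}\dG(Y_n(0),Y_n(t))>C\delta^{a/500}\Big)\le C\delta^p .
\end{equation}
Subdivide $[0,\delta]$ dyadically until the mesh first falls below $1/(ns_n)$. Let $\sigma_j=\sigma(2^{-j}\delta s_n)$. Consider two neighbouring points of level $j$. Call them \emph{bad} if the tree at the left point has at most $(K+1)n$ edges and the two maps are more than $\sigma_j^{1/500}$ apart. By Lemma \ref{lem:two} with a large exponent $p'$, some pair is bad on an event of measure at most
\[
C\sum_j2^j\sigma_j^{p'}\le C\delta^p+o(1).
\]
Suppose that no pair is bad. By induction on the level, the maps at all grid points are within
\[
\sum_j\sigma_j^{1/500}\le C\delta^{a/500}+o(1)
\]
of $Y_n(0)$. Since $\dG$ controls total mass, their trees have at most $(K+1)n$ edges, as the induction requires.

Starting from such a tree, the jump rate is $O(n)$ during the first $n^{1/8}$ jumps. So the probability of $n^{1/8}$ jumps within unscaled time $1/n$ decays faster than any power of $n$. By Lemma \ref{lem:one} with $\Delta=2$, each jump moves the rescaled map by at most $Cn^{-1/4}$. This proves \eqref{eq:max}.

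Now apply \eqref{eq:max} with $(n,K)$ replaced by $(Kn,1)$ and with $\delta=LK^{-1/(2a)}$, in both directions of time. Using $\bN_n=K^{-1/2}\bN_{Kn}$ and \eqref{eq:size}, we find for large $K$ that
\[
\limsup_{n\to\infty}\ \bN_n\Big(\sup_{|t|\le L}|T(s_nt)|>2Kn\Big)\le CK^{-1/2},
\]
with $C$ independent of $K$. On the complementary event, cover $[-L,L]$ by $O(1/\delta)$ intervals of length $\delta$. Apply \eqref{eq:max} to each of them, with $p=2$ and with $2K$ in place of $K$. Let $\delta\downarrow0$ and then $K\to\infty$.
\end{proof}

\section{Identification of the limit}\label{sec:fdd}

\subsection{The limit of the ancestral chain}

Let $\nu$ be the measure $c_*a(1+a)x^{-2-a}\,ds\,dx$ on intervals $[s,s+x]$. Consider a Poisson random measure of pairs (height, interval) with intensity $\Leb\otimes\nu$.

Given a compact interval $J$, possibly a point, define $J^\delta(h)$ as follows. Go through the atoms of height at most $h$ and length at least $\delta$, in order of height. Whenever an atom meets the current interval, replace the current interval by their union. Then $J^\delta(h)$ increases as $\delta\downarrow0$. Each endpoint moves as a compound Poisson process, whose L\'evy tail increases to $c_*y^{-a}$. Hence $J^\delta(h)$ converges to a compact interval $J(h)$. Each endpoint of $J(h)$ has been displaced by an $a$-stable variable, whose law has no atoms if $h>0$.

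\begin{lemma}\label{lem:chain}
If $J_0/s_n\to J$ and $h_n/\sqrt n\to h$, then the ancestral chain satisfies $J_{h_n}/s_n\to J(h)$ in distribution.
\end{lemma}

\begin{proof}
For each step $i$, take two independent stationary chains on $\BR$, and use them for the siblings during $J_i$, as in Lemma \ref{lem:palm}(i). Subtrees of siblings evolve autonomously, both forwards and backwards in time. So a sibling whose life meets $J_i$ may be given the whole of its history from these chains. Then $J_{i+1}$ contains the life of each child of the two roots that meets $J_i$.

Let $J^\delta_0=J_0$. Let $J^\delta_{i+1}$ be the union of $J^\delta_i$ with those of these lives that meet it and have length at least $\delta s_n$. By induction, $J^\delta_i\subset J_i$.

At each step the lives have intensity $2\Lambda$. By Proposition \ref{prop:exp}, $\sqrt n$ times this intensity converges vaguely to $\nu$ after rescaling time by $s_n$. The mass of the long lives that meet a fixed bounded window also converges. By Lemma \ref{lem:palm}(iii), a step contains two such lives with probability $O(1/n)$. So the long lives meeting the window converge to the Poisson random measure above. Almost surely, the endpoints of its atoms differ from each other and from those of $J$. Hence $J^\delta_{h_n}/s_n\to J^\delta(h)$ in distribution.

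Let $\xi_n\ge\xi^\delta_n$ be the rescaled displacements of the right endpoints of $J_{h_n}$ and $J^\delta_{h_n}$. The first is a rescaled sum of i.i.d.\ variables with tail $g$. By Proposition \ref{prop:exp}, it converges in law to the stable displacement of $J(h)$. The second converges to the same law as $n\to\infty$ and then $\delta\downarrow0$. In this double limit, $\bE[e^{-\xi_n^\delta}-e^{-\xi_n}]\to0$, so $\xi_n-\xi_n^\delta\to0$ in probability. The same argument applies to the left endpoints.
\end{proof}

\subsection{Moments at several times}

Write $X_n(t)=X_n(T(s_nt))=(v_t,e_t,Z_t)$. Fix times $t_1,\ldots,t_k$, not necessarily distinct. For each group of indices that share the same time, fix an order. Let $\phi$ be continuous with compact support in $([0,\infty)\times\BR)^k$, and define
\[
\langle\phi\rangle=\int\phi\big((e_{t_i}(r_i),Z_{t_i}(r_i))_{i\le k}\big)\,dr_1\cdots dr_k .
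\]
The integral is over $r_i\in[0,v_{t_i}]$ that respect the chosen orders. It is a continuous function of the codes.

For $R>0$, let $M_R(t)$ be $1/n$ times the number of non-root vertices of $T(s_nt)$ at height at most $R\sqrt n$. We claim that
\begin{equation}\label{eq:expmom}
\bN_n\big[M_R(t)^j\big]\le C_R^{\,j}\,j!\qquad\text{for all }j\ge1 .
\end{equation}
Indeed, let $y_h$ be the expectation of $e^{z\,\#}$, where $\#$ counts the vertices at heights $1,\ldots,h$. Then $y_0=1$ and $y_{h+1}=1/(2-e^zy_h)$. By induction, $y_h\le1+5zh$ as long as $zh^2\le c$. Taking $h=\lceil R\sqrt n\,\rceil$ and $z=c/h^2$ gives \eqref{eq:expmom}.

\begin{proposition}\label{prop:mom}
$\bN_n[\langle\phi\rangle]$ converges as $n\to\infty$.
\end{proposition}

\begin{proof}
Consider $k$-tuples of non-root vertices, at height $O(\sqrt n)$, in which the $i$-th vertex is alive at time $s_nt_i$. We call these vertices \emph{marks}. Together with the root, they span a subtree $\mathbf{s}$ of the genealogy of all vertices that ever live. We regard $\mathbf{s}$ as an unordered tree with numbered marks. We compute the expected number of tuples that span a given $\mathbf{s}$, working from the leaves to the root.

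For a non-root vertex $w$ of $\mathbf{s}$, weight $\Lambda$ by the number of ways to find, in a history, marks that span the part of $\mathbf{s}$ above $w$. Let $\mu_w$ be the resulting measure of the life interval. It is determined recursively.
\begin{itemize}
\item If $w$ is a leaf carrying the single mark $i$, then $\mu_w$ is the law of the piece containing $s_nt_i$. This piece has length $O(1)$ in probability. A leaf with several marks has total mass at most $1$.
\item If $w$ is unmarked and has one child, then $\mu_w$ arises from the measure of that child by one step of the ancestral chain. This preserves total mass.
\item At any other vertex, Lemma \ref{lem:palm}(iii) bounds the total mass by a constant times the product of the total masses of the children.
\end{itemize}
The last bound also applies at the root. If the root has a single child $w$, then the expected number of tuples equals the total mass of $\mu_w$. In all cases, this number is bounded uniformly in $\mathbf{s}$.

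Call $\mathbf{s}$ \emph{generic} if its root has one child, its branch points are binary, and the marks are $k$ distinct leaves. It then consists of $2k-1$ paths between the root, the branch points and the marks. Any other $\mathbf{s}$ consists of at most $2k-2$ such paths, so there are only $O(n^{k-1})$ non-generic trees.

Each vertex accounts for contour time $1/n$ in $\langle\phi\rangle$. So each tuple has weight $\sqrt n\cdot n^{-k}$ in $\bN_n[\langle\phi\rangle]$, and non-generic trees contribute $O(n^{-1/2})$. Up to $o(1)$, the generic ones give a Riemann sum, of mesh $n^{-1/2}$, over their $2k-1$ rescaled path lengths. By dominated convergence, it suffices to show that the summand converges when these rescaled lengths converge to positive limits.

We argue by induction from the leaves, using Lemma \ref{lem:chain} along each path. At a branch point, the two limiting intervals are independent and their endpoints have no atoms. So they either overlap in their interiors or lie at a positive distance. In the second case, the weight tends to $0$ by Lemma \ref{lem:palm}(iii), since the parent would have to survive the gap. In the first case, Lemma \ref{lem:palm}(ii) gives weight $1$ to each of the two left-right orders. By (iii), the life of the parent is then the union of the two lives, up to $O(1)$ in probability.

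The left-right orders at the branch points determine the contour order of marks that are alive at the same time. The rescaled label increments along the paths are independent of everything else, and converge to Gaussian variables. Hence the summand converges.
\end{proof}

The proof gives the limiting moments explicitly. One sums over plane binary trees with $k$ numbered leaves and integrates over edge lengths. An interval starts as $\{t_i\}$ at leaf $i$ and grows towards the root as $J(\cdot)$ does. At every branch point the two intervals are required to overlap, and are replaced by their union.

\subsection{Proofs of Theorem \ref{thm:main} and Proposition \ref{prop:main}}

By \eqref{eq:size}, the restrictions of $\bN_n$ to $\{|T(0)|\ge\varepsilon n\}$ have bounded mass. Under them, $(X_n(t),Y_n(t))$ is tight for each fixed $t$, by stationarity, (F3), \eqref{eq:dcirc} and \eqref{eq:small}. The same facts show that every limit satisfies $Y(t)=\Psi(X(t))$, with $X(t)=(0,0,0)$ when $v_t=0$.

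Tightness at fixed times and Proposition \ref{prop:modulus} imply that $Y_n$ is tight in $\mathbb{D}(\BR,\BM)$, and that all its limits are continuous \cite[Chapter 3]{EK}. It remains to show that, for times $t_1=0,t_2,\ldots,t_l$, the limit law of $(X_n(t_i))_{i\le l}$ is unique.

Take a subsequence along which the restrictions converge for all $\varepsilon>0$. Their limits define a $\sigma$-finite measure $\bN'$ on $\{v_0>0\}$. Consider a functional $\langle\phi\rangle$ with at least one mark at time $0$. By \eqref{eq:expmom} and H\"older's inequality, it is uniformly integrable on $\{|T(0)|\ge\varepsilon n\}$. The contribution of $\{|T(0)|<\varepsilon n\}$ is uniformly small as $\varepsilon\downarrow0$, by H\"older's inequality and the bound
\[
\bN_n\big[(|T|/n)^k;\ |T|<\varepsilon n\big]\le C\varepsilon^{k-1/2}.
\]
Hence $\bN'[\langle\phi\rangle]$ is the limit in Proposition \ref{prop:mom}, and does not depend on the subsequence. By approximation, this extends to all bounded measurable $\phi$ that vanish above some height.

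Fix a continuous, compactly supported $\chi\colon[0,\infty)\to[0,1]$, and let $M_i=\int_0^{v_{t_i}}\chi(e_{t_i}(r))\,dr$. For $\phi\ge0$, all mixed moments of $(M_1,\ldots,M_l)$ under the finite measure $\langle\phi\rangle\cdot\bN'$ are determined. By \eqref{eq:expmom}, these moments determine the law of this vector. So $\bN'[\langle\phi\rangle f(M_1,\ldots,M_l)]$ is determined for all measurable $f\ge0$.

Taking for $f$ suitable negative powers of the non-zero $M_i$, we can normalize the sampling measures. Letting $\chi\uparrow1$, we obtain the joint law of the volumes $v_{t_i}$ and of i.i.d.\ uniform samples from each $[0,v_{t_i}]$, recorded with their order, heights and labels. The order recovers the sample points by the law of large numbers, and the codes are continuous. So $\bN'$ is determined. This proves convergence on $\{|T(0)|\ge\varepsilon n\}$ for every $\varepsilon$. Theorem \ref{thm:main} is the case $\varepsilon=1$, with the law of $Y(0)$ given by \eqref{eq:size} and (F3).

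We turn to Proposition \ref{prop:main}. By stationarity, the same convergence holds on $\{\vol\,Y_n(s)\ge\varepsilon\}$ for every $s$. The limiting volumes have no atoms in $(0,\infty)$, so these limits agree on intersections. They define $\bN$ and give (i). Part (ii) is inherited from the stationary chain, using \eqref{eq:size} and (F3). Part (iii) follows on replacing $n$ by $\lambda n$.

For (iv), let $t>0$. The event that $[0,s_nt]$ contains no ring has $\bN_n$-measure $\sqrt n\,G(s_nt)$, which tends to $\frac12c_*t^{-a}$. After the first ring, the chain restarts from $\bullet$. Its law at any later time is then at most $\pi/\pi(\bullet)=2\pi$. So it has $\varepsilon n$ or more edges at time $s_nt$ with conditional probability $O(n^{-1/2})$. Therefore
\[
\bN\big(\vol\,Y(0)>\varepsilon,\ \vol\,Y(t)>\varepsilon\big)\le\tfrac12c_*t^{-a}
\]
for every $\varepsilon>0$. Letting $\varepsilon\downarrow0$ completes the proof.\qed

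\begin{thebibliography}{99}

\bibitem{ADH} R.~Abraham, J.-F.~Delmas and P.~Hoscheit. A note on the Gromov--Hausdorff--Prokhorov distance between (locally) compact metric measure spaces. \emph{Electron. J. Probab.} 18, 2013.

\bibitem{BO} A.~Borodin and G.~Olshanski. Infinite-dimensional diffusions as limits of random walks on partitions. \emph{Probab. Theory Related Fields} 144, 2009.

\bibitem{BDG} J.~Bouttier, P.~Di Francesco and E.~Guitter. Geodesic distance in planar graphs. \emph{Nuclear Phys. B} 663, 2003.

\bibitem{Bud} T.~Budzinski. On the mixing time of the flip walk on triangulations of the sphere. \emph{C. R. Math. Acad. Sci. Paris} 355, 2017.

\bibitem{Bur} D.~L.~Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1, 1973.

\bibitem{CS} A.~Caraceni and A.~Stauffer. Polynomial mixing time of edge flips on quadrangulations. \emph{Probab. Theory Related Fields} 176, 2020.

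\bibitem{CM} N.~Curien and C.~Marzouk. R\'emy's diffusion on Brownian trees. arXiv:2606.27035.

\bibitem{DS} J.~Dub\'edat and H.~Shen. Stochastic Ricci flow on compact surfaces. \emph{Int. Math. Res. Not.}, 2022.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{FKL} G.~Fayolle, M.~Krikun and J.-M.~Lasgouttes. Birth and death processes on certain random trees: classification and stationary laws. \emph{Probab. Theory Related Fields} 128, 2004.

\bibitem{FR} V.~F\'eray and K.~Rivera-Lopez. Up-down chains and scaling limits: application to permuton- and graphon-valued diffusions. arXiv:2512.20338.

\bibitem{FPRW} N.~Forman, S.~Pal, D.~Rizzolo and M.~Winkel. The Aldous diffusion: a stationary evolution of the Brownian CRT. arXiv:2305.17269.

\bibitem{FRSW} N.~Forman, D.~Rizzolo, Q.~Shi and M.~Winkel. Diffusions on a space of interval partitions: the two-parameter model. arXiv:2008.02823.

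\bibitem{FS} F.~Foutel-Rodier and E.~Schertzer. Convergence of genealogies through spinal decomposition with an application to population genetics. \emph{Probab. Theory Related Fields} 187, 2023.

\bibitem{Go} W.~G\"otze. \emph{Complex Dynamics of Glass-Forming Liquids: A Mode-Coupling Theory}. Oxford University Press, 2008.

\bibitem{HRE} P.~H.~W.~van der Hoek, A.~Rosa and R.~Everaers. Amoeba Monte Carlo algorithms for random trees with controlled branching activity: efficient trial move generation and universal dynamics. arXiv:2406.19547.

\bibitem{Ke} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.

\bibitem{La} A.~Lambert. The contour of splitting trees is a L\'evy process. \emph{Ann. Probab.} 38, 2010.

\bibitem{LG10} J.-F.~Le Gall. Geodesics in large planar maps and in the Brownian map. \emph{Acta Math.} 205, 2010.

\bibitem{LG13} J.-F.~Le Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41, 2013.

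\bibitem{LGM} J.-F.~Le Gall and G.~Miermont. Scaling limits of random trees and planar maps. In \emph{Probability and Statistical Physics in Two and More Dimensions}, Clay Math. Proc. 15, 2012.

\bibitem{LMW} W.~L\"ohr, L.~Mytnik and A.~Winter. The Aldous chain on cladograms in the diffusion limit. \emph{Ann. Probab.} 48, 2020.

\bibitem{Mi} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210, 2013.

\bibitem{PR} G.~Perrupato and T.~Rizzo. Exact dynamical equations for kinetically-constrained-models. arXiv:2212.05132.

\bibitem{Pe} L.~A.~Petrov. Two-parameter family of infinite-dimensional diffusions on the Kingman simplex. \emph{Funct. Anal. Appl.} 43, 2009.

\bibitem{RW} D.~Rogers and M.~Winkel. A Ray--Knight representation of up-down Chinese restaurants. \emph{Bernoulli} 28, 2022.

\bibitem{SSV} R.~L.~Schilling, R.~Song and Z.~Vondra\v{c}ek. \emph{Bernstein Functions: Theory and Applications}, 2nd edition. De Gruyter, 2012.

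\bibitem{SW} Q.~Shi and M.~Winkel. Up-down ordered Chinese restaurant processes with two-sided immigration, emigration and diffusion limits. arXiv:2012.15758.

\end{thebibliography}
\end{document}
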